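\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{ex}{Example}
\newtheorem{qu}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Infinity harmonic functions up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for infinity harmonic functions in bounded domains of $\R^n$, $n\ge2$. We prove that the solution is $C^{1,\alpha}$ up to the boundary when the boundary and the data are $C^{1,\beta}$. We also find all moduli $\omega$ for which a $C^{1,\omega}$ boundary and $C^{1,\omega}$ data force the gradient to be continuous up to the boundary: they are the ones with $\int_0^1\omega(t)^2\,dt/t<\infty$.
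\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and let $g$ be continuous. The problem
\begin{equation}\label{D}
\triangle_\infty u:=\sum_{i,j}u_{x_i}u_{x_j}u_{x_ix_j}=0\ \ \mbox{in}\ \Omega,\qquad u=g\ \ \mbox{on}\ \partial\Omega
\end{equation}
has exactly one viscosity solution $u\in C(\bar\Omega)$, see [J93][ACJ04]. Solutions of the equation are called infinity harmonic functions (IHFs). They enjoy the \textit{comparison with cones property (CCP)} of [CEG01]: if $V$ is bounded and open, $u\in C(\bar V)$ is an IHF in $V$, and $c(x)=b+s|x-x_0|$ with $b,s\in\R$, then each of the inequalities $u\le c$ and $u\ge c$ passes from $\partial(V\setminus\{x_0\})$ to $V$.

In the interior, IHFs are $C^1$ in the plane by Savin [S05] and $C^{1,\alpha}$ in the plane by Evans and Savin [ES08]. They are differentiable in all dimensions by Evans and Smart [ES11]. A recent preprint of OpenAI [O26] gives an interior $C^{1,\alpha}$ estimate for all $n\ge3$, and makes no claim at the boundary.

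Much less is known there. Wang and Yu [WY12] proved that $u\in C^1(\bar\Omega)$ if $n=2$ and $\partial\Omega$ and $g$ are $C^2$. In higher dimensions they proved that $u$ is differentiable at each boundary point if $\partial\Omega$ and $g$ are $C^1$; see also Hong [H13]. Hong [H14] then showed that on a planar $C^1$ domain the gradient can be discontinuous along the boundary. For a recent account of the problem see [WJ26]. To our knowledge three questions have remained open: whether $Du$ is continuous up to a smooth boundary when $n\ge3$, whether it is H\"older continuous up to the boundary in any dimension, and where between $C^1$ and $C^2$ the threshold lies. We answer all three.

A \textit{modulus} is a continuous, concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. A function is $C^{1,\omega}$ if its gradient has a multiple of $\omega$ as a modulus of continuity. A domain is $C^{1,\omega}$ if near each boundary point it is, in suitable orthonormal coordinates, the region above the graph of such a function. We take $g$ to be defined on $\R^n$. Our first theorem is a global H\"older estimate for the gradient, and the second is a sharp criterion for its continuity.

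\begin{thm}\label{T1}
Let $0<\beta\le1$, let $\Omega$ and $g$ be $C^{1,\beta}$, and let $u$ solve \eqref{D}.

(i) There is $\alpha>0$, depending only on $\beta$, such that $u$ has a gradient $Du(z)$ at every $z\in\partial\Omega$ and
$$|u(x)-u(z)-Du(z)\cdot(x-z)|\le C|x-z|^{1+\alpha}\quad\mbox{for all}\ x\in\bar\Omega.$$

(ii) There is $\alpha'>0$, depending only on $n$ and $\beta$, such that $\|u\|_{C^{1,\alpha'}(\bar\Omega)}\le C$.

\noindent Here $C$ depends only on $\Omega$, $\beta$ and $\|g\|_{C^{1,\beta}}$.
\end{thm}

\begin{thm}\label{T2}
Let $n\ge2$ and let $\omega$ be a modulus.

(i) If $\int_0^1\omega(t)^2\frac{dt}{t}<\infty$ and $\Omega$ and $g$ are $C^{1,\omega}$, then the solution of \eqref{D} is in $C^1(\bar\Omega)$.

(ii) If $\int_0^1\omega(t)^2\frac{dt}{t}=\infty$, there are a bounded $C^{1,\omega}$ domain $\Omega$ and a smooth $g$ for which the solution of \eqref{D} is not in $C^1(\bar\Omega)$.
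\end{thm}

The interior estimate (Theorem \ref{T3} below) is used only in the last step of the proofs of Theorem \ref{T1}(ii) and Theorem \ref{T2}(i). For $n\ge3$ these two statements therefore rest on the preprint [O26]. Everything else is independent of it, including the continuity of $Du$ along $\partial\Omega$ in Theorem \ref{T2}(i).

The method has a parallel in the work of Hong and Zhao [HZ19] on exterior domains. In their main case the blow downs of $u$ are linear, and the difficulty is to show that they all agree. They solve Dirichlet problems across the obstacle and shift the solutions vertically, until a solution of a simpler problem lies on one side of $u$. That one-sided bound leaves only one choice for the blow down.

At a boundary point we meet the same difficulty for blow ups whose centers move along $\partial\Omega$, and we resolve it by one-sided bounds as well. For Theorem \ref{T2} we put under $u$, at every nearby boundary point, a chain of cones whose slope drops by only $O(\omega^2)$ from one scale to the next. For Theorem \ref{T1} a rate is needed. We solve Dirichlet problems in half balls and shift the solutions below and above $u$. For the resulting flat problem we show that at each scale a better plane can be placed on one of the two sides.

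This last iteration follows the pattern of Krylov's boundary estimate [K83] for uniformly elliptic equations. Here it has to be run in thin tubes around the direction of the gradient, and uniformly as that direction becomes tangent to the boundary. The proportions of the tubes (width $\sqrt\ve$ for flatness $\ve$) are familiar from the interior theory, see [ES08]. Blow ups at a fixed boundary point were used in [WY12][H13].

Section 2 collects known facts and treats the flat problem. Theorem \ref{T1} is proved in Section 3 and Theorem \ref{T2}(i) in Section 4. Section 5 contains the counterexample for Theorem \ref{T2}(ii) and two questions.

\section{Preliminaries}

We use the following facts freely (see [ACJ04][C08]). On a bounded open set $V$ the Dirichlet problem is solvable for continuous data, the comparison principle holds, and $\Lip(u,\bar V)=\Lip(u,\partial V)$. Locally uniform limits of IHFs are IHFs. A nonnegative IHF in a domain is either positive or identically zero.

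The next theorem is due to [ES08] for $n=2$ and to [O26] for $n\ge3$.

\begin{thm}\label{T3}
There are $\alpha_n\in(0,1)$ and $C_n$ such that every bounded IHF $u$ in $B_1\subset\R^n$ satisfies $\|Du\|_{C^{0,\alpha_n}(B_{1/2})}\le C_n\osc_{B_1}u$.
\end{thm}

Let $\Omega$ and $g$ be $C^{1,\omega}$. For $z\in\partial\Omega$ let $N(z)$ be the inner unit normal and $\xi(z)$ the tangential part of $Dg(z)$. After multiplying $\omega$ by a constant, we can find $r_0>0$ such that, whenever $z\in\partial\Omega$ and $t=|x-z|<r_0$,
\begin{equation}\label{geo}
\begin{aligned}
&x\in\Omega &&\mbox{if}\ (x-z)\cdot N(z)>t\omega(t),\\
&x\notin\bar\Omega &&\mbox{if}\ (x-z)\cdot N(z)<-t\omega(t),\\
&|g(x)-g(z)-\xi(z)\cdot(x-z)|\le t\omega(t) &&\mbox{if}\ x\in\partial\Omega.
\end{aligned}
\end{equation}
The solution $u$ is Lipschitz on $\bar\Omega$. We extend it to $\R^n$ with the same Lipschitz constant.

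Write $H=\{x_n>0\}$ and $B_r^+=B_r\cap H$. Once a vector $\xi\in\partial H$ is fixed, we put
$$p_a=\xi+ae_n,\qquad P_a(x)=p_a\cdot x\qquad(a\in\R).$$
These are the planes that equal $\xi\cdot x$ on $\partial H$. Cones are compared with planes through the identity
\begin{equation}\label{id}
|y|-|y\cdot\nu|=\frac{\dist(y,\R\nu)^2}{|y|+|y\cdot\nu|}\qquad(|\nu|=1,\ y\ne0).
\end{equation}

The main estimate for the flat problem is the following.

\begin{prop}\label{P1}
There is an absolute constant $\gamma\in(0,1)$ with this property. Let $h$ be an IHF in $B_R^+$ which is $L$-Lipschitz on $\overline{B_R^+}$ and equals $\xi\cdot x$ on $\bar B_R\cap\partial H$. Then for some $a\in[-L,L]$,
$$|h(x)-P_a(x)|\le8L\Big(\frac{|x|}{R}\Big)^{\gamma}x_n\quad\mbox{in}\ \overline{B_R^+}.$$
In particular, a Lipschitz IHF in $H$ which equals $\xi\cdot x$ on $\partial H$ is one of the planes $P_a$.
\end{prop}

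For $\xi=0$ and $h\ge0$, the last assertion goes back to Bhattacharya [B05].

Let $I=[a^-,a^+]$ be an interval of length $\sigma>0$. We say that $h$ is \textit{trapped by $I$} on a subset of $\bar H$ if $P_{a^-}\le h\le P_{a^+}$ there. Choose an endpoint $a$ of $I$ of largest absolute value, so that $\sigma\le2|a|$, and set
$$\nu=\frac{p_a}{|p_a|},\qquad\ve=\frac{|a|\sigma}{|p_a|^2}\in(0,2],\qquad x^\perp=x-(x\cdot\nu)\nu.$$
Define a norm and a family of tubes by
$$\|x\|_I=\max\Big(|x\cdot\nu|,\frac{|x^\perp|}{\sqrt\ve}\Big),\qquad T_r(I)=\{x\in\bar H:\|x\|_I\le r\}.$$
Note that $|x|\le2\|x\|_I$.

\begin{lemma}\label{L1}
There are absolute constants $\theta,\kappa\in(0,\frac12)$ with this property. Let $h\in C(T_r(I))$ be an IHF in the interior of $T_r(I)$, trapped by $I$ on $T_r(I)$. Then there is an interval $I'\subset I$ of length $(1-\theta)\sigma$ such that $T_{\kappa r}(I')\subset T_r(I)$ and $h$ is trapped by $I'$ on $T_{\kappa r}(I')$.
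\end{lemma}

\begin{proof}
We may change the signs of $h,\xi,I$, divide them by $|p_a|$, and rescale $x$. So assume that $r=1$, $a>0$ and $|p_a|=1$. Then
$$\nu=p_a,\qquad I=[a-\sigma,a],\qquad\ve=a\sigma\le2a^2,\qquad\sigma^2\le2\ve,$$
and $|p_b|\le1$ for all $b\in I$. We drop $I$ from the notation and write $s=x\cdot\nu$ and $\varphi=P_a-h$. Since $|x_n-as|\le|x^\perp|$, we have
\begin{equation}\label{phi}
0\le\varphi(x)\le\sigma x_n\le3\ve\|x\|\quad\mbox{in}\ T_1.
\end{equation}
The same inequality shows that for any $r>0$,
\begin{equation}\label{core}
x\in\bar H,\ \ \|x\|=r,\ \ |x^\perp|\le\tfrac14\sqrt\ve\,r\quad\Longrightarrow\quad s=r,\ \ \sigma x_n\ge\tfrac12\ve r.
\end{equation}
Indeed, in this case $|s|=r$ and $|x^\perp|\le ar/2$, so $x_n\ge0$ rules out $s=-r$. We fix the constants
$$\delta=10^{-6},\qquad\rho=\delta/48,\qquad\theta=\delta/2000,\qquad\kappa=2\theta\rho/9.$$

\textit{Step 1. Placing a plane on one side.} Let $0<\mu\le\frac18$, $b=a-\mu\sigma$ and $0<r\le1$, and fix one of the signs $\pm$. We claim that if
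\begin{equation}\label{bar}
\pm(h-P_b)(x)\le\frac{|x^\perp|^2}{48r}-3\mu^2\ve r\quad\mbox{for all}\ x\in\bar H\ \mbox{with}\ \|x\|=r,
\end{equation}
then $\pm(h-P_b)\le0$ in $T_{\mu r}$.

We have $b\ge\frac34a$, hence $\frac34\le|p_b|\le1$. Fix $x_0\in T_{\mu r}$, put $\nu_b=p_b/|p_b|$, and consider the cone
$$c(x)=P_b(x_0)\pm|p_b|\big(|x-x_0\pm6r\nu_b|-6r\big).$$
For $x\in T_r$ we have $|x-x_0|\le3r$, so the vertex is not in $T_r$. Let $d$ be the distance from $x$ to the line $x_0+\R\nu_b$. By \eqref{id},
$$\pm(c-P_b)(x)\ge\frac{|p_b|\,d^2}{18r}\ge\frac{d^2}{24r}.$$
The point of that line nearest to $x$ is $x_0+tp_b$ with $|t|\le4r$. Also $|p_b^\perp|\le\mu\sigma\le\mu\sqrt{2\ve}$ and $|x_0^\perp|\le\mu\sqrt\ve\,r$. Hence $|x^\perp|\le d+7\mu\sqrt\ve\,r$, and
$$\pm(c-P_b)(x)\ge\frac{|x^\perp|^2}{48r}-3\mu^2\ve r.$$
By \eqref{bar}, $\pm(h-c)\le0$ on the part of $\partial T_r$ where $\|x\|=r$. The same holds on $T_r\cap\partial H$, where $h=P_b$. By \textit{CCP} it holds at $x_0$, where $c=P_b$. The claim follows.

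\textit{Step 2. Cones at a test point.} Let $y=\rho\nu$. We claim that
\begin{equation}\label{lip}
|h(x)-h(y)|\le(1+6\ve\rho)|x-y|\quad\mbox{in}\ T_1.
\end{equation}
By \textit{CCP} it is enough to check this for $x\in\partial T_1$.

If $x_n=0$, choose $b\in I$ with $h(y)=P_b(y)$. Then $h(x)=P_b(x)$, and $|h(x)-h(y)|\le|x-y|$.

If $\|x\|=1$ and $|x-y|\ge\frac16$, choose $b\in I$ with $h(x)=P_b(x)$. Since $|h(y)-P_b(y)|\le\sigma y_n=\ve\rho$, we get $|h(x)-h(y)|\le|x-y|+\ve\rho$, which is enough.

If $\|x\|=1$ and $|x-y|<\frac16$, then $|s|<1$, so $|x^\perp|=\sqrt\ve$. By \eqref{phi} and \eqref{id}, $|h(x)-h(y)|\le|s-\rho|+3\ve\le|x-y|$. This proves \eqref{lip}.

As $12\rho=\delta/4$, \eqref{lip} gives, for $x\in T_1$ with $|x-y|\le2\rho$,
\begin{align}
\varphi(x)&\ge\varphi(y)-\big(|x-y|-(s-\rho)\big)-\tfrac14\delta\ve\rho,\label{low}\\
\varphi(x)&\le\varphi(y)+\big(|x-y|-(\rho-s)\big)+\tfrac14\delta\ve\rho.\label{up}
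\end{align}

\textit{Step 3. The alternative.} Suppose first that $\varphi(y)>\delta\ve\rho$. Take $r=2\rho$ and $\mu=\theta$, and let $x\in\bar H$, $\|x\|=r$. If $|x^\perp|^2<\delta\ve r^2/8$, then $s=2\rho$ by \eqref{core}, and $|x-y|\le2\rho$. So \eqref{low} and \eqref{id} give
$$\varphi(x)\ge\tfrac12\delta\ve r-\frac{|x^\perp|^2}{r}-\tfrac18\delta\ve r\ge\tfrac14\delta\ve r.$$
If $|x^\perp|^2\ge\delta\ve r^2/8$, we use only $\varphi\ge0$. In both cases
$$\varphi(x)+\frac{|x^\perp|^2}{48r}\ge\frac{\delta\ve r}{384}\ge4\mu\ve r.$$
Since $h-P_b=\mu\sigma x_n-\varphi\le3\mu\ve r-\varphi$, \eqref{bar} holds with the plus sign. Thus $h$ is trapped by $I'=[a-\sigma,a-\theta\sigma]$ on $T_{2\theta\rho}$.

Suppose next that $\varphi(y)\le\delta\ve\rho$. Take $r=\rho/100$ and $\mu=10^{-3}$, and let $x\in\bar H$, $\|x\|=r$. By \eqref{up} and \eqref{id},
$$\varphi(x)\le2\delta\ve\rho+\frac{|x^\perp|^2}{\rho}=\frac{\ve r}{5000}+\frac{|x^\perp|^2}{100r}.$$
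By \eqref{core}, $\mu\sigma x_n+\frac{|x^\perp|^2}{100r}\ge\frac{\ve r}{2000}$. Therefore
$$(P_b-h)(x)=\varphi(x)-\mu\sigma x_n\le\frac{|x^\perp|^2}{50r}-\frac{3\ve r}{10^4},$$
and \eqref{bar} holds with the minus sign. Thus $h\ge P_{a-\sigma/1000}$ on $T_{\mu r}$, which contains $T_{2\theta\rho}$. In particular $h$ is trapped by $I'=[a-(1-\theta)\sigma,a]$ on $T_{2\theta\rho}$.

\textit{Step 4. The new tube.} It remains to show that $\|x\|_I\le9\|x\|_{I'}$. Let $a',\nu',\ve'$ be the quantities attached to $I'$. The right endpoint of $I'$ is at least $a-\theta\sigma\ge a/2$. Hence $a/2\le|a'|\le a$, $|p_{a'}|\ge\frac12$ and $\ve'\le4\ve$. Since $\|\sigma e_n\|_I\le2$ and $p_{a'}=\nu-(a-a')e_n$, we get $\|\nu'\|_I\le6$. Every vector $w$ satisfies $\|w\|_I\le\sqrt{2/\ve}\,|w|$. Splitting $x$ along $\nu'$ and its orthogonal complement, we obtain
$$\|x\|_I\le\big(6+\sqrt{2\ve'/\ve}\,\big)\|x\|_{I'}\le9\|x\|_{I'}.\qedhere$$
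\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We may assume $R=L=1$. Then $|\xi|\le1$, and $h$ is trapped by $I_0=[-1,1]$ on $\overline{B_1^+}\supset T_{1/2}(I_0)$. Lemma \ref{L1} produces nested intervals $I_j$ of length $\sigma_j=2(1-\theta)^j$ such that $h$ is trapped by $I_j$ on $T_{\kappa^j/2}(I_j)$.

Since $|p_b|^2\le2$ for $b\in I_0$, the number $\ve$ attached to $I_j$ is at least $\sigma_j^2/4$. So $\|x\|_{I_j}\le2|x|/\sigma_j$, and the $j$-th tube contains the closed half ball of radius $q^j/2$, where $q=(1-\theta)\kappa$. If $a$ is the common point of the $I_j$, then $|h-P_a|\le\sigma_jx_n$ in that half ball. This gives the estimate, with $\gamma$ defined by $q^\gamma=1-\theta$.

For the last assertion, note that $a=h_{x_n}(0)$ does not depend on $R$, and let $R\to\infty$.
\end{proof}

\section{Proof of Theorem 1}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) Assume $z=0$, $N(0)=e_n$ and $u(0)=0$. Let $\xi=\xi(0)$ and $L=\Lip(u,\R^n)$, so that $|\xi|\le L$. Let $r$ be small. By \eqref{geo}, each point of $\bar B_r\cap\partial H$ is within $Cr^{1+\beta}$ of $\partial\Omega$. Hence
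\begin{equation}\label{flat}
|u(x',0)-\xi\cdot x|\le Cr^{1+\beta}\quad\mbox{for}\ x=(x',x_n)\in\bar B_r.
\end{equation}
Put $\tilde u(x)=u(x)-u(x',0)+\xi\cdot x$, and let $h$ be the IHF in $B_r^+$ with boundary values $\tilde u$. Both $\tilde u$ and $h$ are $3L$-Lipschitz and equal $\xi\cdot x$ on the flat boundary. So $|h-\tilde u|\le6Lx_n$ in $\overline{B_r^+}$.

A boundary point of $\Omega\cap B_r^+$ either lies on $\partial B_r^+$ or has $x_n\le Cr^{1+\beta}$. In both cases $|h-u|\le Cr^{1+\beta}$ there. By the comparison principle, two vertical shifts of $h$ lie below and above $u$:
$$h-Cr^{1+\beta}\le u\le h+Cr^{1+\beta}\quad\mbox{in}\ \Omega\cap B_r^+.$$
At the points of $\bar\Omega\cap B_r$ with $x_n\le0$ we have $|x_n|\le Cr^{1+\beta}$, and \eqref{flat} applies. Thus Proposition \ref{P1} gives $a\in[-3L,3L]$ with
$$|u(x)-P_a(x)|\le Cr^{1+\beta}+Cr^{-\gamma}|x|^{1+\gamma}\quad\mbox{in}\ \bar\Omega\cap B_r.$$

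Given a small $\rho$, choose $r$ so that $\rho=r^{1+\beta/2}$. We obtain a number $a(\rho)$ such that
$$|u-P_{a(\rho)}|\le C\rho^{1+\alpha}\quad\mbox{in}\ \bar\Omega\cap B_\rho,\qquad\alpha=\frac{\beta\gamma}{2+\beta}.$$
Evaluating at $\rho e_n/4\in\Omega$ gives $|a(\rho)-a(\rho')|\le C\rho^\alpha$ for $\rho/2\le\rho'\le\rho$. Hence $a(\rho)$ has a limit $a$ as $\rho\to0$, and $|a(\rho)-a|\le C\rho^\alpha$. This proves (i), with $Du(0)=p_a$, for small $|x|$. For the other $x$ it follows from the Lipschitz bound.

(ii) Let $\ell_z$ be the affine function in (i). If $z,z'\in\partial\Omega$ and $\rho=|z-z'|$ is small, then $|\ell_z-\ell_{z'}|\le C\rho^{1+\alpha}$ on $B_{\rho/2}(z+\rho N(z))\subset\Omega$. Hence
\begin{equation}\label{bb}
|Du(z)-Du(z')|\le C|z-z'|^\alpha\quad\mbox{for}\ z,z'\in\partial\Omega.
\end{equation}

Let $x\in\Omega$, $d=\dist(x,\partial\Omega)$, and let $z$ be a nearest boundary point. By Theorem \ref{T3},
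\begin{equation}\label{int}
|Du(y)-Du(x)|\le C\big(|y-x|/d\big)^{\alpha_n}\quad\mbox{for}\ y\in B_{d/2}(x).
\end{equation}
By (i), $|u-\ell_z|\le Cd^{1+\alpha}$ in $B_d(x)$. Difference quotients of $u-\ell_z$ at $x$ with step $td$, $0<t<\frac12$, then give $|Du(x)-Du(z)|\le C(d^\alpha/t+t^{\alpha_n})$. Take $t=d^{\alpha/2}$ if $d$ is small, and use the Lipschitz bound otherwise. We get
\begin{equation}\label{ib}
|Du(x)-Du(z)|\le Cd^{\alpha\alpha_n/2}.
\end{equation}

Finally let $x,y\in\bar\Omega$ with $\rho=|x-y|<1$. If $\dist(x,\partial\Omega)\ge2\sqrt\rho$, use \eqref{int}. Otherwise both points are within $3\sqrt\rho$ of $\partial\Omega$, and we use \eqref{ib} and \eqref{bb}. In both cases $|Du(x)-Du(y)|\le C\rho^{\alpha'}$ with $\alpha'=\alpha\alpha_n/4$.
\end{proof}

\section{Proof of Theorem 2(i)}

The following lemma carries a lower bound from one scale down to all smaller scales. It is the place where the square of $\omega$ appears.

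\begin{lemma}\label{L2}
Let $0<m\le M$. There are $c,C>0$, depending only on $m$ and $M$, with this property. Let $z\in\partial\Omega$ and $p=\xi(z)+aN(z)$, where $|\xi(z)|\le M$ and $2m\le a\le M$. Suppose that $0<r<r_0$, $\eta>0$,
$$u(x)\ge u(z)+p\cdot(x-z)-\eta r\quad\mbox{in}\ \bar\Omega\cap\bar B_r(z),$$
and $E:=\eta+\omega(r)+\int_0^r\omega(t)^2\frac{dt}t\le c$. Then
$$u\Big(z+t\frac p{|p|}\Big)\ge u(z)+(|p|-CE)\,t\quad\mbox{for}\ 0<t\le r.$$
\end{lemma}

\begin{proof}
Assume $z=0$, $N(0)=e_n$ and $u(0)=0$, and let $\xi=\xi(0)$. All constants below depend only on $m$ and $M$. For $b\in[m,M]$ and $0<\lambda\le r$, let $\nu_b=p_b/|p_b|$, $d_b(x)=\dist(x,\R\nu_b)$ and
$$K_{b,\lambda}(x)=|p_b|\big(2\lambda-|x-2\lambda\nu_b|\big).$$
The vertex of this cone is outside $\bar B_\lambda$. By \eqref{id},
\begin{equation}\label{K}
\frac{|p_b|\,d_b^2}{6\lambda}\le P_b-K_{b,\lambda}\le\frac{|p_b|\,d_b^2}{2\lambda}\quad\mbox{in}\ \bar B_\lambda.
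\end{equation}
We also have $|d_b(x)-d_{b'}(x)|\le C|b-b'||x|$.

Put $c_0=m/(2M)$. Since $\nu_b\cdot e_n\ge c_0$, every $x$ satisfies
\begin{equation}\label{tr}
d_b(x)\ge\tfrac14c_0|x|\quad\mbox{or}\quad|x_n|\ge\tfrac12c_0|x|.
\end{equation}
We may assume $\omega(r)<c_0/2$. By \eqref{geo}, the first alternative then holds on $\partial\Omega\cap\bar B_r$, and in $\bar\Omega\cap\bar B_r$ the second one means $x_n\ge\frac12c_0|x|$. On $\partial\Omega\cap\bar B_\lambda$ we have $|u-P_b|\le(1+M)\omega(\lambda)|x|$, and therefore
\begin{equation}\label{sq}
K_{b,\lambda}(x)-u(x)\le(1+M)\omega(\lambda)|x|-\frac{c_1|x|^2}{\lambda}\le A\,\omega(\lambda)^2\lambda
\end{equation}
with constants $c_1,A>0$.

Define $\lambda_j=24^{-j}r$, $\eta_0=\eta$, and $\eta_j=A\omega(\lambda_j)^2$ for $j\ge1$. Let
$$b_0=a,\qquad b_{j+1}=b_j-96\eta_j/c_0.$$
As $\omega$ is nondecreasing, $\sum_j\eta_j\le CE$. So $0\le a-b_j\le CE$, and $b_j\in[m,M]$ if $c$ is small. We claim that
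\begin{equation}\label{ind}
u\ge K_{b_j,\lambda_j}-\eta_j\lambda_j\quad\mbox{in}\ \bar\Omega\cap\bar B_{\lambda_j}.
\end{equation}
For $j=0$ this follows from the hypothesis and \eqref{K}.

Assume \eqref{ind} for some $j$. Write $b,\lambda$ for $b_j,\lambda_j$, write $b',\lambda'$ for $b_{j+1},\lambda_{j+1}$, and let $\delta=b-b'$. For small $c$ we have $|p_b|\le2|p_{b'}|$. On $\bar\Omega\cap\partial B_{\lambda'}$, \eqref{K} and $\lambda=24\lambda'$ give
$$K_{b,\lambda}-K_{b',\lambda'}\ge\delta x_n+\frac{|p_{b'}|d_{b'}^2}{6\lambda'}-\frac{|p_b|d_b^2}{48\lambda'}\ge\delta x_n+\frac{m\,d_{b'}^2}{12\lambda'}-C\delta^2\lambda'.$$
Now $\delta\le CE$ is small. Hence in each case of \eqref{tr} the right side is at least $\frac14c_0\delta\lambda'=\eta_j\lambda$. Thus $u\ge K_{b',\lambda'}$ on $\bar\Omega\cap\partial B_{\lambda'}$. On $\partial\Omega\cap\bar B_{\lambda'}$ we have $u\ge K_{b',\lambda'}-\eta_{j+1}\lambda'$ by \eqref{sq}. By \textit{CCP}, \eqref{ind} holds for $j+1$.

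Let $\lambda_{j+1}<t\le\lambda_j$. The point $x=t\nu_a$ is in $\Omega$ by \eqref{geo}, and $d_{b_j}(x)\le CEt$. By \eqref{ind} and \eqref{K},
$$u(x)\ge P_{b_j}(x)-CE^2t-24\eta_jt\ge(|p_a|-CE)\,t.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Fix a boundary point. We may assume that it is $0$, with $N(0)=e_n$ and $u(0)=0$. Let $\xi=\xi(0)$. By a \textit{blow up} we mean the restriction to $\bar H$ of a locally uniform limit of
$$v_k(x)=\frac{u(z_k+r_kx)-u(z_k)}{r_k},\qquad z_k\in\partial\Omega,\quad z_k\to0,\quad r_k\to0^+.$$
Every such sequence has a convergent subsequence. By \eqref{geo} and the continuity of $N(\cdot)$ and $\xi(\cdot)$, a blow up is a Lipschitz IHF in $H$ which equals $\xi\cdot x$ on $\partial H$. By Proposition \ref{P1} it is a plane $P_b$.

We show that all blow ups agree. Let $P_a$ be one obtained with $z_k=0$. Changing the sign of $u$ if necessary, assume $a\ge0$. Let $P_b$ be any other blow up. Given $\eta>0$, there are arbitrarily small $r$ with
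\begin{equation}\label{one}
|u-P_a|\le\eta r\ \ \mbox{in}\ \bar\Omega\cap\bar B_r,\qquad\Lip(g,\partial\Omega\cap\bar B_r)\le|\xi|+\eta.
\end{equation}
For $z\in\partial\Omega\cap B_{r/2}$ it follows that
$$|u(x)-u(z)|\le(|p_a|+4\eta)|x-z|$$
on $\partial(\Omega\cap B_r)$, and by \textit{CCP} also in $\Omega\cap B_r$. Passing to the blow up gives $|p_b|\le|p_a|+4\eta$. As $\eta$ is arbitrary, $|b|\le a$. If $a=0$, this already shows $b=a$.

Let $a>0$. For $z\in\partial\Omega$ put $p(z)=\xi(z)+aN(z)$, so that $p(z)\to p_a$ as $z\to0$. By \eqref{one}, for all $z\in\partial\Omega$ close enough to $0$,
$$u(x)\ge u(z)+p(z)\cdot(x-z)-3\eta r\quad\mbox{in}\ \bar\Omega\cap\bar B_{r/2}(z).$$
Apply Lemma \ref{L2} with radius $r/2$, $m=a/2$ and $M=a+|\xi|+1$. The number $E$ is as small as we like if $\eta$ and $r$ are small. Taking $z=z_k$ and $t=r_k$ and letting $k\to\infty$, we get
$$P_b\big(p_a/|p_a|\big)\ge|p_a|-CE.$$
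Hence $p_b\cdot p_a\ge|p_a|^2$, that is, $b\ge a$. So $b=a$ in this case too.

Taking $z_k=0$, we see that $u$ is differentiable at $0$ with $Du(0)=p_a$. The same then holds at every boundary point. Given $z_k\to0$ on $\partial\Omega$, choose $r_k$ so small that $v_k$ is within $1/k$ of $Du(z_k)\cdot x$ on the part of $B_1$ that corresponds to $\Omega$. Since $v_k\to P_a$, we get $Du(z_k)\to p_a$. Thus $Du$ is continuous along $\partial\Omega$.

Finally let $x_k\in\Omega$ with $x_k\to0$. Take for $z_k$ a nearest boundary point and let $r_k=|x_k-z_k|$. Then $v_k$ is an IHF in $B_1(N(z_k))$, $N(z_k)\to e_n$, and $v_k\to P_a$ locally uniformly in $H$. By Theorem \ref{T3} the gradients converge uniformly near $e_n$. Hence $Du(x_k)=Dv_k(N(z_k))\to p_a$. Therefore $Du$ is continuous on $\bar\Omega$.
\end{proof}

\section{Counterexamples}

Let $\omega$ be a modulus with $\int_0^1\omega(t)^2\frac{dt}t=\infty$. Replacing $\omega$ by $\min(\omega,1)$, we may assume $\omega\le1$. Put $\Gamma(t)=\int_0^t\omega$. By concavity, $\frac12t\omega(t)\le\Gamma(t)\le t\omega(t)$. We first show that the gradient vanishes at a convex tip with profile $\Gamma$.

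\begin{prop}\label{P2}
Suppose that near the origin $\Omega=\{x_n>\Gamma(|x'|)\}$. Let $u$ be a nonnegative Lipschitz IHF in $\Omega$ which vanishes on $\partial\Omega$ near the origin. Then $u(x)=o(|x|)$ as $x\to0$.
\end{prop}

\begin{proof}
Let $U_\lambda(x)=|x+\lambda e_n|-\lambda$. This is a $1$-Lipschitz cone, it is nonincreasing in $\lambda$, and $U_\lambda\le|x|$. By \eqref{id},
\begin{equation}\label{U}
x_n+\frac{|x'|^2}{4\lambda}\le U_\lambda(x)\le x_n+\frac{|x'|^2}{2\lambda}\quad\mbox{in}\ \overline{B_\lambda^+}.
\end{equation}
For small $\lambda$, let $A(\lambda)$ be the least $A\ge0$ such that $u\le AU_\lambda$ in $\bar\Omega\cap\bar B_\lambda$. It is finite because $u\le Cx_n$ near $0$, and it is nondecreasing in $\lambda$. It suffices to show that $A(\lambda)\to0$.

Let $h=\lambda/32$, $0<\vartheta\le1$ and $t=\vartheta h/32$. We claim that
\begin{equation}\label{gain}
\omega(t)\ge\vartheta\quad\Longrightarrow\quad A(h)\le(1-2^{-13}\vartheta^2)A(\lambda).
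\end{equation}
We may assume $A(\lambda)=1$. Write $\Gamma=\Gamma(t)$, so that $\vartheta t/2\le\Gamma\le t$, and let $z=te_1+\Gamma e_n\in\partial\Omega$. Then $|z|\le\lambda/2$, and $U_\lambda(z)\le2\Gamma$ by \eqref{U}. On $\bar\Omega\cap\partial B_\lambda$ we therefore have
$$u(x)\le U_\lambda(z)+|x-z|\le\Big(1+\frac{4\Gamma}\lambda\Big)|x-z|.$$
Since $u=0$ on $\partial\Omega\cap\bar B_\lambda$, \textit{CCP} gives $u(x)\le(1+4\Gamma/\lambda)|x-z|$ in $\bar\Omega\cap\bar B_\lambda$.

Now let $x\in\bar\Omega\cap\partial B_h$. If $|x'|\le t$, then $x_n-\Gamma\ge h/2$ and $|x-z|\le2h$. By \eqref{id} and \eqref{U},
$$u(x)\le x_n-\Gamma+\frac{4t^2}h+\frac{8\Gamma h}\lambda\le x_n-\frac\Gamma2\le U_h(x)-2^{-7}\vartheta^2h.$$
If $|x'|>t$, then by \eqref{U},
$$u(x)\le U_\lambda(x)\le U_h(x)-\frac{|x'|^2}{8h}\le U_h(x)-2^{-13}\vartheta^2h.$$
As $U_h(x)\le h$, in both cases $u\le(1-2^{-13}\vartheta^2)U_h$ at $x$. This also holds on $\partial\Omega\cap\bar B_h$, and \eqref{gain} follows from \textit{CCP}.

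Fix a small $h_0$, and let $h_j=32^{-j}h_0$ and $\vartheta_j=\omega(h_j^2)$. The divergence of the integral gives $\sum\vartheta_j^2=\infty$. The indices with $\vartheta_j<32h_j$ contribute a finite amount to this sum. For every other $j\ge1$ we have $\vartheta_jh_j/32\ge h_j^2$, so \eqref{gain} applies with $h=h_j$ and $\vartheta=\vartheta_j$. Hence $A(h_j)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. In $\R^{n-1}$ put $c_k=2^{-k}e_1$ and $\rho_k=2^{-k-2}$, and define
$$f(x')=-\sum_{k\ge3}\chi\Big(\frac{|x'-c_k|}{\rho_k}\Big)\big(\Gamma(\rho_k)-\Gamma(|x'-c_k|)\big)\le0.$$
The terms have disjoint supports. By the concavity of $\omega$, the gradient $\omega(|x'|)x'/|x'|$ of $\Gamma(|x'|)$ has modulus of continuity $3\omega$. Concavity also gives $\omega(\rho_k)t/\rho_k\le\omega(t)$ for $t\le\rho_k$. It follows that the gradient of the $k$-th term is bounded by $C\omega(\rho_k)$ and has modulus $C\omega$, with $C$ independent of $k$. Hence $f$ is $C^{1,\omega}$.

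Take a bounded smooth domain $\Omega_0$ with $B_1^+\subset\Omega_0\subset H$, and let
$$\Omega=\Omega_0\cup\{x:f(x')<x_n\le0\}.$$
This is a $C^{1,\omega}$ domain. Let $g$ be a smooth function of $x_n$ which is zero for $x_n\le\frac12$ and positive for $x_n>\frac12$. The solution $u$ of \eqref{D} is Lipschitz, and it is positive in $\Omega$.

At each point $z_k=(c_k,-\Gamma(\rho_k))$, Proposition \ref{P2} applies after a translation. So $Du(z_k)=0$, and $z_k\to0$. On the other hand $B_{1/2}(y)\subset\Omega$ for $y=e_n/2$, and \textit{CCP} gives $u(x)\ge u(y)(1-2|x-y|)$ in this ball. Thus $u(te_n)\ge2u(y)t$ for $0<t<\frac12$, while $u(0)=0$. Therefore $u\notin C^1(\bar\Omega)$.
\end{proof}

\begin{ex}
Let $\omega(t)=|\log t|^{-s}$ for small $t$, where $s>0$. By Theorem \ref{T2}, a $C^{1,\omega}$ boundary and $C^{1,\omega}$ data guarantee $u\in C^1(\bar\Omega)$ exactly when $s>\frac12$. The usual Dini condition would require $s>1$.
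\end{ex}

\begin{ex}
Aronsson's function $|x_1|^{4/3}-|x_2|^{4/3}$ is an IHF which vanishes on the hyperplane $\{x_1=x_2\}$. So the exponent $\gamma$ in Proposition \ref{P1} cannot exceed $\frac13$.
\end{ex}

Our exponents are very small, and we have not tried to optimize them. We end with two questions that the proofs leave open.

\begin{qu}
Does Proposition \ref{P1} hold with $\gamma=\frac13$?
\end{qu}

\begin{qu}
What is the largest exponent in Theorem \ref{T1}(i) for a given $\beta$?
\end{qu}

\end{document}
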